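\documentclass{article}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}

\title{Brunn--Minkowski inequality for exit times\\ of stable processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We prove that the expected exit time of a strictly $\alpha$-stable L\'evy process, raised to the power $1/\alpha$, is superadditive under Minkowski addition of open sets. In particular it is concave on every convex domain, which settles a conjecture of Kulczycki. We also show that the Brascamp--Lieb theorem on log-concavity of survival probabilities and ground states fails for the fractional Laplacian in narrow cones.
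\end{abstract}

\section{Introduction}\label{s:I}

The basic functions of classical potential theory inherit convexity from the domain. In 1971 Makar-Limanov \cite{ML} showed that the square root of the expected exit time of Brownian motion from a convex planar domain is concave. In 1976 Brascamp and Lieb \cite{BL} proved that the heat kernel, the survival probability and the ground state of a convex domain are log-concave. In 1985 Kennington \cite{Ke} and Borell \cite{Bo85} extended the theorem of Makar-Limanov to all dimensions and to Green potentials of concave functions. Borell also allowed the domain to vary, and obtained the Brunn--Minkowski inequality for the torsional rigidity (see \cite{Co} for the case of equality).

For the fractional Laplacian $\Delta^{\alpha/2}$, $0<\alpha<2$, the {\it size} of the corresponding functions is well understood. After the work of Chen, Kim and Song on $C^{1,1}$ domains \cite{CKS}, Bogdan and Grzywny \cite{BG} showed that the heat kernel of a right circular cone $D$ satisfies
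\begin{equation}\label{eq:fact}
p^D_t(x,y)\approx P_x(\tau_D>t)\,P_y(\tau_D>t)\,p_t(x,y)\,.
\end{equation}
Here $\tau_D$ is the exit time of the isotropic $\alpha$-stable process and $p_t$ is the free heat kernel. Bogdan, Grzywny and Ryznar \cite{BGR} then proved (\ref{eq:fact}) for all $\kappa$-fat domains and $t\le 1$. In these papers the survival probability is controlled by expected exit times and, in cones, by the Martin kernel.

Much less is known about the {\it shape} of these functions. Ba\~nuelos, Kulczycki and M\'endez-Hern\'andez \cite{BKM} proved a partial concavity of the ground state of a box, and Ba\~nuelos and DeBlassie \cite{BD} proved that ground states are superharmonic for special values of $\alpha$. Both papers are motivated by the question whether the Brascamp--Lieb theorem extends to stable processes. In 2017 Kulczycki \cite{Ku} proved that
$$
s_D(x)=E_x\tau_D
$$
is concave if $\alpha=1$ and $D$ is a bounded convex domain in the plane. He conjectured that, in every dimension, $s_D$ is concave for $\alpha\le1$ and $s_D^{1/\alpha}$ is concave for $\alpha>1$. His proof relies on the harmonic extension to a half-space, as does the Brunn--Minkowski inequality of Novaga and Ruffini \cite{NR} for the Riesz capacity with $\alpha=1$. These are the closest earlier results known to us.

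Our main result, Theorem~\ref{t:main}, implies that
\begin{equation}\label{eq:BM}
s_{D_0+D_1}(x_0+x_1)^{1/\alpha}\ \ge\ s_{D_0}(x_0)^{1/\alpha}+s_{D_1}(x_1)^{1/\alpha}\,,\qquad x_0\in D_0\,,\ x_1\in D_1\,.
\end{equation}
This holds for all $d\ge1$ and $0<\alpha<2$, for {\it arbitrary} open sets $D_0,D_1\subset\Rd$, and for {\it every} strictly $\alpha$-stable L\'evy process, possibly nonsymmetric and with a singular L\'evy measure. The theorem also covers Green potentials and exponential killing.

It follows that $s_D^{1/\alpha}$ is concave on every convex domain. This proves Kulczycki's conjecture, and for $\alpha<1$ it is stronger than the conjecture. The exponent $1/\alpha$ is optimal for $d\ge2$. We further obtain the Brunn--Minkowski inequality for the fractional torsional rigidity, and the optimal concavity of the Martin kernel of a convex cone.

The probability of surviving in a convex domain up to an independent {\it exponential} time also has a concave $1/\alpha$-th power. At a {\it fixed} time the picture is different. For all $d\ge2$ and $0<\alpha<2$ we show that $x\mapsto P_x(\tau_D>t)$ has a nonconvex superlevel set if $D$ is a narrow right circular cone (Theorem~\ref{t:surv}), and that the ground state of a narrow finite cone is not log-concave (Theorem~\ref{t:gs}). Thus the theorems of Makar-Limanov, Kennington and Borell extend to the fractional Laplacian, and the theorem of Brascamp and Lieb does not.

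The proof of (\ref{eq:BM}) uses a maximum principle in doubled variables, an idea of Korevaar \cite{Ko} and Kennington \cite{Ke}. The new ingredient is Lemma~\ref{l:ray}. It expresses the generator applied to $f$ through the lengths of the parts of rays that lie under the graph of $f^{1/(1+\alpha)}$. On each ray we can then apply the one-dimensional Brunn--Minkowski inequality. Inequalities for integrals along rays are familiar in convex geometry, see Ball \cite{Ba}.

Section~\ref{s:open} contains the proof of the main theorem. Concavity and the cases of equality are treated in Section~\ref{s:convex}, and cones in Section~\ref{s:cones}. We end this section by fixing the setting.

Let $d\ge1$, $0<\alpha<2$, and let $(X_t,P_x)$ be a strictly $\alpha$-stable L\'evy process in $\Rd$. This means that under $P_0$ the processes $(X_{h^\alpha t})$ and $(hX_t)$ have the same law for each $h>0$. The L\'evy measure $\nu$ then satisfies
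\begin{equation}\label{eq:hom}
\int F(h\xi)\,\nu(d\xi)=h^\alpha\int F(z)\,\nu(dz)\,,\qquad h>0\,,\ F\ge 0\,.
\end{equation}
By \cite[Theorems 14.7 and 31.5]{Sa}, there is $b\in\Rd$ such that the generator is
\begin{equation}\label{eq:L}
Lf(x)=\lim_{\eps\to0}\Big[\int_{|z|>\eps}\big(f(x+z)-f(x)\big)\,\nu(dz)+\eps^{1-\alpha}\,b\cdot\nabla f(x)\Big]\,.
\end{equation}
Namely, $b=0$ if $\alpha<1$, $b$ is the drift if $\alpha=1$, and $b=-\int_{|z|>1}z\,\nu(dz)$ if $\alpha>1$. The limit exists for every bounded Borel $f$ which is $C^2$ near $x$, and $L[f(x+h\,\cdot)](0)=h^\alpha Lf(x)$. In the {\it isotropic} case, $\nu(dz)=\mathcal A_{d,\alpha}|z|^{-d-\alpha}dz$, $b=0$ and $L=\Delta^{\alpha/2}$.

For open $D$ we put $\tau_D=\inf\{t\ge0:X_t\notin D\}$. If bounded open sets $W_n$ with $\overline{W_n}\subset W_{n+1}$ increase to $D$, then $\tau_{W_n}\uparrow\tau_D$ almost surely, by quasi-left continuity. For $0<r\le\infty$ and $F\ge0$ we let
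$$
G^r_DF(x)=E_x\int_0^{\tau_D}e^{-t/r^\alpha}F(X_t)\,dt\,.
$$
Thus $G^\infty_D$ is the Green operator and $G^\infty_D1=s_D$. If $r<\infty$ and $\ee$ is an independent exponential variable with mean one, then
\begin{equation}\label{eq:exp}
G^r_D1(x)=r^\alpha P_x(\tau_D>r^\alpha \ee)\,.
\end{equation}
We write $|A|$ for the Lebesgue measure of $A$. The letters $c,C$ stand for positive constants that may change from line to line, and $f\approx g$ means $cg\le f\le Cg$.

\section{Open sets}\label{s:open}

We call $f:\Rd\to[0,\infty)$ a {\it profile} if it is bounded, Borel, $C^2$ near the origin, and $f(0)=1$. For a profile $f$ we define
$$
A_f(\xi)=\big\{h>0:\ h<f(h\xi)^{1/(1+\alpha)}\big\}\,,\qquad \xi\in\Rd\,.
$$
This set is bounded and contains all sufficiently small $h>0$.

\begin{lem}\label{l:ray}
For every profile $f$,
$$
Lf(0)=\lim_{\eps\to0}\Big[(1+\alpha)\int_{|\xi|>\eps}\big(|A_f(\xi)|-1\big)\,\nu(d\xi)+\eps^{1-\alpha}\,b\cdot\nabla f(0)\Big]\,.
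$$
\end{lem}

\begin{proof}
Let $w=f^{1/(1+\alpha)}$, $N=\sup w\geq 1$ and $k(z,h)={\bf 1}_{\{h<w(z)\}}-{\bf 1}_{\{h<1\}}$. Then
$$
f(z)-1=(1+\alpha)\int_0^N k(z,h)\,h^\alpha dh\,,\qquad |A_f(\xi)|-1=\int_0^N k(h\xi,h)\,dh\,.
$$
By Fubini's theorem and (\ref{eq:hom}),
\begin{align*}
\int_{|z|>\eps}\big(f(z)-1\big)\,\nu(dz)&=(1+\alpha)\int_0^N h^\alpha\int_{|z|>\eps}k(z,h)\,\nu(dz)\,dh\,,\\
(1+\alpha)\int_{|\xi|>\eps}\big(|A_f(\xi)|-1\big)\,\nu(d\xi)&=(1+\alpha)\int_0^N h^\alpha\int_{|z|>\eps h}k(z,h)\,\nu(dz)\,dh\,.
\end{align*}
The inner integrals differ by an integral over the shell between the radii $\eps$ and $\eps h$. On this shell $|z|\le N\eps$. So for small $\eps$ we can have $k(z,h)\ne0$ there only if $|h-1|\le|w(z)-1|\le C\eps$. For such $h$ the $\nu$-measure of the shell is
$$
\nu(\{|z|>1\})\,\eps^{-\alpha}\,|1-h^{-\alpha}|\le C\eps^{1-\alpha}\,.
$$
Hence the two expressions differ by $O(\eps^{2-\alpha})$, and the lemma follows from (\ref{eq:L}).
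\end{proof}

\begin{lem}\label{l:key}
Let $\theta_0,\theta_1>0$ and $\theta_0+\theta_1=1$. Let $f_0,f_1,f$ be profiles such that
\begin{equation}\label{eq:hyp}
f(\theta_0z_0+\theta_1z_1)^{1/(1+\alpha)}\ge\theta_0f_0(z_0)^{1/(1+\alpha)}+\theta_1f_1(z_1)^{1/(1+\alpha)}
\end{equation}
whenever $f_0(z_0)f_1(z_1)>0$. Then
\begin{equation}\label{eq:key}
Lf(0)-\sum_{i=0,1}\theta_iLf_i(0)=(1+\alpha)\int\Big(|A_f(\xi)|-\sum_{i=0,1}\theta_i|A_{f_i}(\xi)|\Big)\,\nu(d\xi)\,,
\end{equation}
and the integrand is nonnegative for every $\xi$.
\end{lem}

\begin{proof}
Let $h_i\in A_{f_i}(\xi)$ and $h=\theta_0h_0+\theta_1h_1$. Taking $z_i=h_i\xi$ in (\ref{eq:hyp}) we get $f(h\xi)^{1/(1+\alpha)}>h$. Thus
\begin{equation}\label{eq:incl}
A_f(\xi)\supset\theta_0A_{f_0}(\xi)+\theta_1A_{f_1}(\xi)\,.
\end{equation}
Both sets on the right are nonempty, so the integrand is nonnegative by the Brunn--Minkowski inequality on the line.

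The inequality (\ref{eq:hyp}) holds near $z_0=z_1=0$ and is an equality at this point. Therefore $\nabla f(0)=\nabla f_0(0)=\nabla f_1(0)$. When we apply Lemma~\ref{l:ray} to the left-hand side of (\ref{eq:key}), the terms with $b$ cancel. Monotone convergence gives (\ref{eq:key}).
\end{proof}

\begin{cor}\label{c:touch}
Let $0\le\kappa\le1$ and $q=\alpha+\kappa$. Let $U_0,U_1,U\ge0$ be bounded Borel functions which are $C^2$ near $x_0$, $x_1$ and $x=x_0+x_1$, respectively. Suppose that
$$
U(y_0+y_1)^{1/q}\ge U_0(y_0)^{1/q}+U_1(y_1)^{1/q}\quad\mbox{whenever }\ U_0(y_0)U_1(y_1)>0\,.
$$
Suppose also that $v_i:=U_i(x_i)^{1/q}>0$ and $v:=U(x)^{1/q}=v_0+v_1$. Then
$$
v^{1-\kappa}LU(x)\ge v_0^{1-\kappa}LU_0(x_0)+v_1^{1-\kappa}LU_1(x_1)\,.
$$
\end{cor}

\begin{proof}
Put $\theta_i=v_i/v$ and consider the profiles
\begin{equation}\label{eq:prof}
f_i(z)=v_i^{-q}\,U_i(x_i+v_iz)\,,\qquad f(z)=v^{-q}\,U(x+vz)\,.
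\end{equation}
Since $x+v(\theta_0z_0+\theta_1z_1)=(x_0+v_0z_0)+(x_1+v_1z_1)$, we have
\begin{equation}\label{eq:hypq}
f(\theta_0z_0+\theta_1z_1)^{1/q}\ge\theta_0f_0(z_0)^{1/q}+\theta_1f_1(z_1)^{1/q}\quad\mbox{if }\ f_0(z_0)f_1(z_1)>0\,.
\end{equation}
The function $t\mapsto t^{q/(1+\alpha)}$ is increasing and concave, so (\ref{eq:hyp}) holds. We conclude by Lemma~\ref{l:key}, because $Lf_i(0)=v_i^{-\kappa}LU_i(x_i)$ and $Lf(0)=v^{-\kappa}LU(x)$.
\end{proof}

For a general stable process the potentials $G^r_DF$ need not be smooth. The next lemma replaces them with smooth subsolutions and supersolutions.

\begin{lem}\label{l:app}
Let $D$ be open, $x\in D$, $0<r<\infty$ and $\lambda=r^{-\alpha}$. Let $F:D\to(0,\infty)$ be continuous.
\begin{enumerate}
\item[\rm(a)] If $a<G^r_DF(x)$, then there is a nonnegative $U\in C_c^\infty(D)$ such that $U(x)>a$ and $(\lambda-L)U\le F$ on $D$.
\item[\rm(b)] If $a>G^r_DF(x)$ and $K\subset D$ is compact, then there is a nonnegative $U\in C_c^\infty(D)$ such that $U(x)<a$ and $(\lambda-L)U>F$ on $K$.
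\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma>1$, and let $W',W$ be bounded open sets with $x\in W'$, $\overline{W'}\subset W$ and $\overline W\subset D$. Choose $\delta>0$ so small that $W'+B(0,2\delta)\subset W$, $W+B(0,2\delta)\subset D$, and
$$
\gamma^{-1}F(y)\le F(y')\le\gamma F(y)\qquad\mbox{for }\ y\in W\,,\ |y-y'|\le\delta\,.
$$
The function $u=G^r_WF$ is bounded and vanishes off $W$. Let $\eta\in C_c^\infty(B(0,\delta))$ be a probability density and let $V=\eta*u\in C_c^\infty(D)$. For $|z|<\delta$ we have $W'\subset W+z\subset D$ and $u(x-z)=G^r_{W+z}[F(\cdot-z)](x)$. Hence
\begin{equation}\label{eq:Vx}
\gamma^{-1}G^r_{W'}F(x)\le V(x)\le\gamma\, G^r_DF(x)\,.
\end{equation}

Let $F_W=F{\bf 1}_W$, $t>0$ and $\sigma=t\wedge\inf\{s:|X_s-X_0|\ge\delta\}$. By the strong Markov property,
$$
u(y)\le E_y\Big[e^{-\lambda\sigma}u(X_\sigma)+\int_0^\sigma e^{-\lambda s}F_W(X_s)\,ds\Big]\,,\qquad y\in\Rd\,,
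$$
with equality if $B(y,\delta)\subset W$. The time $\sigma$ depends only on the increments of $X$, so we may convolve this relation with $\eta$. Comparing the result with Dynkin's formula for $V$, we get
$$
E_y\int_0^\sigma e^{-\lambda s}\big[(\lambda-L)V-\eta*F_W\big](X_s)\,ds\le0\,,
$$
with equality if $y\in W'$. We divide by $t$ and let $t\to0$. This gives $(\lambda-L)V\le\eta*F_W$ on $\Rd$, with equality on $W'$. In particular,
\begin{equation}\label{eq:LV}
(\lambda-L)V\le\gamma F\ \mbox{ on }D\,,\qquad (\lambda-L)V\ge\gamma^{-1}F\ \mbox{ on }W'\,.
\end{equation}
For (a), choose $W'$ and $\gamma$ so that $\gamma^{-2}G^r_{W'}F(x)>a$, and take $U=V/\gamma$. For (b), choose $W'\supset K$ and $\gamma$ so that $\gamma^3G^r_DF(x)<a$, and take $U=\gamma^2V$. The assertions follow from (\ref{eq:Vx}) and (\ref{eq:LV}).
\end{proof}

\begin{thm}\label{t:main}
Let $D_0,D_1\subset\Rd$ be open, $r_0,r_1\in(0,\infty]$ and $0\le\kappa\le1$. Put $D=D_0+D_1$, $r=r_0+r_1$ and $q=\alpha+\kappa$. Let $g_0,g_1,g$ be positive continuous functions on $D_0,D_1,D$, respectively, such that $g(y_0+y_1)\ge g_0(y_0)+g_1(y_1)$ for $y_i\in D_i$. Then for all $y_0\in D_0$ and $y_1\in D_1$,
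\begin{equation}\label{eq:main}
\big[G^r_D(g^\kappa)(y_0+y_1)\big]^{1/q}\ \ge\ \big[G^{r_0}_{D_0}(g_0^\kappa)(y_0)\big]^{1/q}+\big[G^{r_1}_{D_1}(g_1^\kappa)(y_1)\big]^{1/q}\,.
\end{equation}
The case $\kappa=0$, $r_0=r_1=\infty$ is {\rm(\ref{eq:BM})}.
\end{thm}

\begin{proof}
By monotone convergence we may assume that $r_0,r_1<\infty$. Suppose that (\ref{eq:main}) fails at some point $(a_0,a_1)$. Both terms on its right-hand side are positive. By Lemma~\ref{l:app} there are nonnegative $U_i\in C_c^\infty(D_i)$ and $U\in C_c^\infty(D)$ such that $U_i(a_i)>0$,
\begin{align}
LU_i&\ge r_i^{-\alpha}U_i-g_i^\kappa\quad\mbox{on }D_i\,,\label{eq:sub}\\
LU&<r^{-\alpha}U-g^\kappa\quad\ \,\mbox{on }\supp U_0+\supp U_1\,,\label{eq:sup}
\end{align}
and the function
$$
\Psi(y_0,y_1)=\big(U_0(y_0)^{1/q}+U_1(y_1)^{1/q}\big)^q-U(y_0+y_1)
$$
is positive at $(a_0,a_1)$. Let $m>0$ be the maximum of $\Psi$ on $\supp U_0\times\supp U_1$, attained at $(x_0,x_1)$. Put $x=x_0+x_1$ and $V=U+m$. Since $LV=LU$ and $V\ge U$, (\ref{eq:sup}) yields
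\begin{equation}\label{eq:contra}
LV(x)<r^{-\alpha}V(x)-g(x)^\kappa\,.
\end{equation}
Let $v_i=U_i(x_i)^{1/q}$ and $v=v_0+v_1$. Then $v^q=V(x)>0$.

Suppose first that one of the numbers $v_i$ vanishes, say $v_0=0$. Then $V(x_0+y)\ge U_1(y)$ for all $y\in\Rd$, with equality at $y=x_1$. By (\ref{eq:L}) and (\ref{eq:sub}),
$$
LV(x)\ge LU_1(x_1)\ge r_1^{-\alpha}V(x)-g_1(x_1)^\kappa\ge r^{-\alpha}V(x)-g(x)^\kappa\,,
$$
which contradicts (\ref{eq:contra}).

If $v_0,v_1>0$, then Corollary~\ref{c:touch} applies to $U_0,U_1,V$. Together with (\ref{eq:sub}) it gives
$$
v^{1-\kappa}LV(x)\ge\sum_{i=0,1}v_i^{1+\alpha}r_i^{-\alpha}-\sum_{i=0,1}v_i^{1-\kappa}g_i(x_i)^\kappa\,.
$$
By H\"older's inequality, the first sum is at least $v^{1+\alpha}r^{-\alpha}$, and the second is at most $v^{1-\kappa}\big(g_0(x_0)+g_1(x_1)\big)^\kappa\le v^{1-\kappa}g(x)^\kappa$. Hence $LV(x)\ge r^{-\alpha}v^q-g(x)^\kappa$, which again contradicts (\ref{eq:contra}).
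\end{proof}

The {\it torsional rigidity} of $D$ is $\mathcal T(D)=\int_Ds_D(x)\,dx$. It is homogeneous of degree $d+\alpha$ under dilations of $D$. After a dilation, the Borell--Brascamp--Lieb inequality \cite{Bo75,BL} takes the following form. Let $u_0,u_1,u\ge0$ have positive integrals, and let $u(x_0+x_1)^{1/\alpha}\ge u_0(x_0)^{1/\alpha}+u_1(x_1)^{1/\alpha}$ whenever $u_0(x_0)u_1(x_1)>0$. Then
\begin{equation}\label{eq:BBL}
\Big(\int_\Rd u\Big)^{1/(d+\alpha)}\ge\Big(\int_\Rd u_0\Big)^{1/(d+\alpha)}+\Big(\int_\Rd u_1\Big)^{1/(d+\alpha)}\,.
\end{equation}
Combining this with (\ref{eq:BM}) gives the next result.

\begin{cor}\label{c:tors}
For all nonempty open sets $D_0,D_1\subset\Rd$,
\begin{equation}\label{eq:tors}
\mathcal T(D_0+D_1)^{1/(d+\alpha)}\ge\mathcal T(D_0)^{1/(d+\alpha)}+\mathcal T(D_1)^{1/(d+\alpha)}\,.
\end{equation}
\end{cor}

\section{Convex sets}\label{s:convex}

In the following statement the potentials are allowed to be infinite.

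\begin{thm}\label{t:conc}
Let $D$ be open and convex, let $g:D\to(0,\infty)$ be concave, and let $0\le\kappa\le1$ and $0<r\le\infty$. Then $[G^r_D(g^\kappa)]^{1/(\alpha+\kappa)}$ is concave on $D$. In particular, the functions
$$
x\mapsto (E_x\tau_D)^{1/\alpha}\qquad\mbox{and}\qquad x\mapsto P_x(\tau_D>t\ee)^{1/\alpha}\,,\quad t>0\,,
$$
are concave on $D$.
\end{thm}

\begin{proof}
Let $\theta_0,\theta_1>0$ and $\theta_0+\theta_1=1$. We apply Theorem~\ref{t:main} with $D_i=\theta_iD$, $r_i=\theta_ir$ and $g_i(y)=\theta_ig(y/\theta_i)$. Here $D_0+D_1=D$ and, by scaling,
$$
G^{r_i}_{D_i}(g_i^\kappa)(\theta_ix_i)=\theta_i^{\alpha+\kappa}\,G^r_D(g^\kappa)(x_i)\,,\qquad x_i\in D\,.
$$
Thus (\ref{eq:main}) at $y_i=\theta_ix_i$ is the asserted concavity. For the last statement take $\kappa=0$ and use (\ref{eq:exp}).
\end{proof}

{\it In the rest of the paper the process is isotropic.} If $D$ is bounded, open and convex, then $s_D$ is continuous on $\Rd$, smooth in $D$, and $\Delta^{\alpha/2}s_D=-1$ in $D$, see \cite{LNM}.

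\begin{thm}\label{t:eq}
Let $D_0,D_1$ be nonempty, bounded, open and convex.
\begin{enumerate}
\item[\rm(a)] Equality holds in {\rm(\ref{eq:BM})} if and only if $D_1-x_1=c\,(D_0-x_0)$ for some $c>0$.
\item[\rm(b)] Equality holds in {\rm(\ref{eq:tors})} if and only if $D_1=cD_0+z$ for some $c>0$, $z\in\Rd$.
\item[\rm(c)] The function $s_{D_0}^{1/\alpha}$ is strictly concave on $D_0$. In particular, $s_{D_0}$ has exactly one critical point in $D_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $D=D_0+D_1$. The conditions in (a) and (b) are sufficient by convexity and scaling.

Assume equality in (\ref{eq:BM}). Define the profiles (\ref{eq:prof}) with $U_i=s_{D_i}$, $U=s_D$ and $\kappa=0$. They satisfy (\ref{eq:hypq}) with $q=\alpha$, and $Lf(0)=Lf_0(0)=Lf_1(0)=-1$. Hence the integrand in (\ref{eq:key}) vanishes for almost every $\xi$.

The function $w_i=f_i^{1/(1+\alpha)}$ is continuous on $\Rd$. By Theorem~\ref{t:conc} it is concave on the convex set $\{w_i>0\}=(D_i-x_i)/v_i$. Therefore $w_i(h\xi)/h$ strictly decreases in $h>0$ as long as it is positive. So the equation $w_i(h\xi)=h$ has a unique positive solution $h_i=h_i(\xi)$, which is continuous in $\xi$, and $A_{f_i}(\xi)=(0,h_i)$. Let $h=\theta_0h_0+\theta_1h_1$. If $h_0\ne h_1$, then (\ref{eq:hypq}) gives
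$$
f(h\xi)^{1/\alpha}\ge\theta_0h_0^{(1+\alpha)/\alpha}+\theta_1h_1^{(1+\alpha)/\alpha}>h^{(1+\alpha)/\alpha}\,.
$$
In view of (\ref{eq:incl}), the open set $A_f(\xi)$ then contains $(0,h]$, and the integrand in (\ref{eq:key}) is positive at $\xi$. Consequently $h_0=h_1$ almost everywhere, hence everywhere. If $w_0(z)>0$ and $\xi=z/w_0(z)$, then $h_1(\xi)=h_0(\xi)=w_0(z)$, which means that $w_1(z)=w_0(z)$. By symmetry $w_0=w_1$. Thus $(D_0-x_0)/v_0=(D_1-x_1)/v_1$, and (a) is proved.

Assume equality in (\ref{eq:tors}). For $x\in D$ let
$$
\psi(x)=\sup\big\{s_{D_0}(y_0)^{1/\alpha}+s_{D_1}(y_1)^{1/\alpha}:\ y_i\in D_i\,,\ y_0+y_1=x\big\}\,.
$$
This function is concave, hence continuous. We have $\psi^\alpha\le s_D$ by (\ref{eq:BM}), and $\int_D\psi^\alpha\ge\mathcal T(D)$ by (\ref{eq:BBL}). So $\psi^\alpha=s_D$ on $D$. If $x_i$ is a maximum point of $s_{D_i}$, it follows that (\ref{eq:BM}) is an equality at $(x_0,x_1)$. Now (b) follows from (a).

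If $s_{D_0}^{1/\alpha}$ is affine on a segment $[x,y]\subset D_0$, then (a), applied to two copies of $D_0$, shows that $D_0-y=c\,(D_0-x)$. Since $D_0$ is bounded, $c=1$ and $x=y$. This proves (c).
\end{proof}

\section{Cones}\label{s:cones}

Let $\Gamma\ne\Rd$ be a nonempty open convex cone with vertex at the origin, and let $M$ be its Martin kernel with the pole at infinity. By \cite[Theorem 3.2]{BB}, $M$ is positive on $\Gamma$ and homogeneous of some degree $\beta\in(0,\alpha)$. The cone is Lipschitz, so by \cite{BPW} there is $C_\Gamma\in(0,\infty)$ such that
\begin{equation}\label{eq:BPW}
\lim_{t\to\infty}t^{\beta/\alpha}P_x(\tau_\Gamma>t)=C_\Gamma M(x)\,,\qquad x\in\Gamma\,.
\end{equation}
By \cite{BGR} and scaling, (\ref{eq:fact}) holds for $D=\Gamma$ and all $t>0$.

\begin{cor}\label{c:cone}
The functions $M^{1/\beta}$ and $\Phi(x)=P_x(\tau_\Gamma>\ee)^{1/\alpha}$ are concave on $\Gamma$. With constants depending on $\Gamma$ and $\alpha$,
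$$
p^\Gamma_t(x,y)\approx\Phi(t^{-1/\alpha}x)^\alpha\,\Phi(t^{-1/\alpha}y)^\alpha\,p_t(x,y)\,,\qquad x,y\in\Gamma\,,\ t>0\,.
$$
\end{cor}

\begin{proof}
The concavity of $\Phi$ is a part of Theorem~\ref{t:conc}. By (\ref{eq:BPW}) and dominated convergence,
$$
\lim_{t\to\infty}t^{\beta/\alpha}P_x(\tau_\Gamma>t\ee)=C_\Gamma M(x)\int_0^\infty e^{-s}s^{-\beta/\alpha}ds\,.
$$
By Theorem~\ref{t:conc}, $M^{1/\alpha}$ is concave. Hence the $1$-homogeneous function $N=M^{1/\beta}$ has convex superlevel sets. For $x,y\in\Gamma$, the point $(x+y)/(N(x)+N(y))$ is a convex combination of $x/N(x)$ and $y/N(y)$. Thus $N(x+y)\ge N(x)+N(y)$, and $N$ is concave.

For the heat kernel it is enough to check that $\Phi(x)^\alpha\approx P_x(\tau_\Gamma>1)$. Clearly,
$$
(1-e^{-1})P_x(\tau_\Gamma>1)\le\Phi(x)^\alpha\le E_x(\tau_\Gamma\wedge1)\,.
$$
Fix a ball $B(z,2)\subset\Gamma$. Let $T$ be the time of the first jump that belongs to $B(z,1)$, and let $H=\{T\le\tau_\Gamma\wedge1\}$. Then $P_x(H)=\nu(B(z,1))\,E_x(T\wedge\tau_\Gamma\wedge1)$. On $H$ we have $B(X_T,1)\subset\overline\Gamma+B(z,2)\subset\Gamma$. By the strong Markov property,
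$$
E_x(\tau_\Gamma\wedge1)\le E_x(T\wedge\tau_\Gamma\wedge1)+P_x(H)\le CP_x(H)\le CP_x(\tau_\Gamma>1)\,.\qedhere
$$
\end{proof}

By homogeneity, no power of $M$ higher than $1/\beta$ is concave. Cones also show that the exponent $1/\alpha$ in Theorem~\ref{t:conc} is optimal for $d\ge2$; this use of narrow cones goes back to \cite{Ku}. Indeed, let $\Gamma$ be a convex right circular cone and $D=\Gamma\cap B(0,2)$. Then $s_D(x)\le C|x|^\beta$ near the vertex \cite[Lemma 4.6]{BB}. If $s_D^p$ is concave for some $p>0$, then $s_D(x)^p\ge c|x|$ on the axis near the vertex, so $p\le1/\beta$. Finally, $\beta\to\alpha$ as the aperture tends to zero, see \cite{BSS}.

We turn to the negative results. Let $d\ge2$ and write $X=(Z,Y)\in\R\times\R^{d-1}$. Both components are isotropic $\alpha$-stable processes. Let $\mu$ be the principal Dirichlet eigenvalue of $-\Delta^{\alpha/2}$ on the unit ball of $\R^{d-1}$, and let $\varrho_a=\inf\{t:|Y_t|\ge a\}$. By \cite[Theorem 1.1]{CKS}, \cite{Ge} and scaling, for $|y|<a$ we have
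\begin{align}
P_y(\varrho_a>t)&\approx e^{-\mu t/a^\alpha}(1-|y|/a)^{\alpha/2}\,,\qquad t\ge a^\alpha\,,\label{eq:ball}\\
E_y\varrho_a&\approx a^\alpha(1-|y|/a)^{\alpha/2}\,.\label{eq:ballE}
\end{align}
In particular $P_y(\varrho_a>t)\le Ce^{-\mu t/a^\alpha}$ for all $t>0$.

In a narrow cone the process can survive either by staying near its starting point or by jumping to the wide part. Convexity breaks down where the two ways are equally likely. To estimate the second one we isolate a long jump by means of the L\'evy system, as in \cite{BG,CKS}.

\begin{thm}\label{t:surv}
Let $d\ge2$, $0<\alpha<2$ and $\Gamma_\eps=\{(s,y)\in\R\times\R^{d-1}:|y|<\eps s\}$. If $\eps>0$ is small enough, then for every $t>0$ the function $x\mapsto P_x(\tau_{\Gamma_\eps}>t)$ has a nonconvex superlevel set.
\end{thm}

\begin{proof}
By scaling we may take $t=1$. Let $A=\eps Z$, so that $\tau=\tau_{\Gamma_\eps}$ is the first time when $|Y|\ge A$. We write $P_{a,y}$ for the law of the process with $(A_0,Y_0)=(a,y)$. It suffices to find a nonconvex superlevel set of $S(a,y)=P_{a,y}(\tau>1)$. Put
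$$
m=d-1+\alpha\,,\qquad \ell=\log(1/\eps)\,,\qquad p=\eps^m/\ell\,,
$$
and define $a_1<a_2$ by
$$
\exp(-\mu a_1^{-\alpha})=p\,,\qquad \exp(-\mu a_2^{-\alpha})=\eps^m\,.
$$
As $\eps\to0$ we have $a_1^{-\alpha}\approx\ell$ and $a_2/a_1\to1$. Below, constants depend only on $d$ and $\alpha$. We claim that, uniformly for $a_1/2\le a\le2a_1$ and $|y|<a$,
\begin{align}
S(a,0)&\ge cp\,,\label{eq:S1}\\
S(a,y)&\ge c\,e^{-\mu/a^\alpha}\big(1-|y|/a-\ell^{-2}\big)_+^{\alpha/2}-o(p)\,,\label{eq:S2}\\
S(a,y)&\le C\big(e^{-\mu/a^\alpha}+p\big)\big(1-|y|/a+\ell^{-2}\big)^{\alpha/2}+o(p)\,.\label{eq:S3}
\end{align}

The claim implies the theorem. Take $y_2$ with $|y_2|=(1-\ell^{-1/2})a_2$, and consider the segment from $(a_1/2,0)$ to $(a_2,y_2)$. At the first end $S\ge cp$, by (\ref{eq:S1}). At the second end $S\ge cp\,\ell^{1-\alpha/4}-o(p)\ge p$, by (\ref{eq:S2}). The segment contains a point $(a_1,y_1)$, and $|y_1|/a_1\to1$ because $a_2/a_1\to1$. By (\ref{eq:S3}), $S(a_1,y_1)=o(p)$.

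To prove (\ref{eq:S1}), let $B\subset\Gamma_\eps$ be the ball with center $(a/\eps,0)$ and radius $a/2$, and let $Q=\{(s,y):2<\eps s<3,\ |y|<1\}$. For $z\in B$ we have $\nu(Q-z)\ge c\eps^m$. By the L\'evy system,
$$
P_{a,0}(\tau_B\le1,\ X_{\tau_B}\in Q)\ge c\,\eps^mE_{a,0}(\tau_B\wedge1)\ge c\,\eps^ma^\alpha\ge cp\,.
$$
The distance from $Q$ to $\Gamma_\eps^c$ exceeds $1/2$, so the strong Markov property gives (\ref{eq:S1}).

For the other two bounds let $a_\pm=a(1\pm\ell^{-2})$ and $\zeta=a\ell^{-4}$. Note that $a_\pm^{-\alpha}-a^{-\alpha}\to0$. We call a jump {\it long} if it changes $A$ by more than $\zeta$. Let $T$ be the time of the first long jump, and let $\sigma$ be the exit time of $A$ from $(a_-,a_+)$. Removing the long jumps from $A-A_0$ leaves a symmetric L\'evy process $\hat A$, for which
$$
\log E\,e^{\pm\hat A_1/\zeta}=C\eps^\alpha\int_{|h|\le\zeta}\big(\cosh(h/\zeta)-1\big)|h|^{-1-\alpha}dh\le C(\eps/\zeta)^\alpha\to0\,.
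$$
By Doob's inequality,
\begin{equation}\label{eq:small}
P_{a,y}(\sigma\le1,\ \sigma<T)\le P\big(\sup_{t\le1}|\hat A_t|\ge\ell^2\zeta\big)\le4e^{-\ell^2}=o(p)\,.
\end{equation}
The L\'evy density of $(A,Y)$ at $(h,z)$ is at most $C\eps^m|h|^{-d-\alpha}$. We record three consequences of this and (\ref{eq:ball}).
\begin{enumerate}
\item[(i)] From any point, the intensity of the long jumps that end with $|Y|<2a$ is at most $C\eps^ma^{d-1}\zeta^{-m}\le C\eps^m\ell^{4m+1}$.
\item[(ii)] From a point with $A\in(a_-,a_+)$, the intensity of the jumps that end in the cone with $A\in dh$, $h>2a$, is at most $C\eps^mh^{-1-\alpha}dh$.
\item[(iii)] There is $c_0>0$ such that $\sup_{z}P_z(\varrho_{3a}>1/2)\le C\eps^{c_0}$.
\end{enumerate}

We have
$$
S(a,y)\ge P_y(\varrho_{a_-}>1)-P_{a,y}(\sigma\le1,\ \sigma<T)-P_{a,y}(T\le1,\ \varrho_{a_-}>1)\,.
$$
On the last event, $Y$ stays in the ball for time at least $1/2$ either before or after a long jump. By the L\'evy system, (i) and (iii), its probability is at most $C\eps^{m+c_0}\ell^{4m+1}=o(p)$. Now (\ref{eq:S2}) follows from (\ref{eq:ball}) and (\ref{eq:small}).

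Similarly,
\begin{equation}\label{eq:split}
S(a,y)\le P_y(\varrho_{a_+}>1)+P_{a,y}(\sigma\le1,\ \sigma<T)+P_{a,y}(T\le\sigma\wedge1,\ \tau>1)\,.
\end{equation}
By the L\'evy system, the last term is at most $\int_0^1P_y(\varrho_{a_+}>t)J(t)\,dt$. Here $J(t)$ is the intensity of the long jumps, each weighted with the probability of surviving for time $1-t$ from its end point, maximized over the starting points with $A\in(a_-,a_+)$. By (i) and (ii), $J(t)\le C\eps^m\ell^{4m+1}$. So, by (iii), the integral over $(1/2,1)$ is $o(p)$.

For $t\le1/2$ we use that, if $|z|<h$, then
\begin{align*}
P_{h,z}(\tau>1/2)&\le P_z(\varrho_{h+a}>1/2)+P\big(\sup_{s\le1}|A_s-A_0|\ge a\big)\\
&\le C\exp\big(-\tfrac{\mu}{2}(h+a)^{-\alpha}\big)+C(\eps/a)^\alpha\,.
\end{align*}
Treating $h\le2a$ by (i) and (iii), and $h>2a$ by (ii), we obtain
$$
\frac{J(t)}{\eps^m}\le C\ell^{4m+1}\big(\eps^{c_0}+(\eps/a)^\alpha\big)+C\int_{2a}^\infty\big(e^{-c/h^\alpha}+(\eps/a)^\alpha\big)\frac{dh}{h^{1+\alpha}}\le C\,.
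$$
Thus the last term in (\ref{eq:split}) is at most $C\eps^mE_y\varrho_{a_+}+o(p)$. Since $\eps^ma^\alpha\approx p$, the estimates (\ref{eq:ball}), (\ref{eq:ballE}) and (\ref{eq:small}) give (\ref{eq:S3}).
\end{proof}

Recall that the principal eigenvalue $\lambda$ of a bounded convex domain $D$ is the minimum of $(2\pi)^{-d}\int|\xi|^\alpha|\hat f(\xi)|^2d\xi$ over the functions $f$ that vanish off $D$ and have $\|f\|_2=1$. The {\it ground state} $\varphi$ is the minimizer which is positive and continuous in $D$.

\begin{thm}\label{t:gs}
Let $d\ge2$ and $0<\alpha<2$. If $R$ is large enough, then the ground state of the finite cone
$$
D=\{(s,y)\in\R\times\R^{d-1}:\ 0<s<R\,,\ |y|<1-s/R\}
$$
is not log-concave.
\end{thm}

\begin{proof}
For $\xi=(\xi_1,\xi')\in\R\times\R^{d-1}$ we have
\begin{equation}\label{eq:symb}
|\xi'|^\alpha\le|\xi|^\alpha\le|\xi_1|^\alpha+|\xi'|^\alpha\,.
\end{equation}
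Let $l=R^{1/(1+\alpha)}$. The domain contains the cylinder $(0,l)\times\{|y|<1-l/R\}$. We test with the product of the ground states of its two factors. By the upper bound in (\ref{eq:symb}),
$$
\lambda\le Cl^{-\alpha}+\mu(1-l/R)^{-\alpha}\le\mu+Cl/R\,.
$$
By the lower bound in (\ref{eq:symb}) and the variational principle on each cross-section,
$$
\lambda\ge\mu\int_D(1-s/R)^{-\alpha}\varphi^2\ge\mu+\frac{\mu\alpha}{R}\int_Ds\,\varphi^2\,.
$$
Hence $\int_Ds\,\varphi^2\le C_1l$. Put $s_0=2C_1l$ and $N(a)=\int_{\{s>a\}}\varphi^2$. Then $N(0)=1$ and $N(s_0)\le1/2$. We take $R$ so large that $s_0<R/4$. If $\varphi$ is log-concave, then so is $N$, because marginals of log-concave functions are log-concave \cite{Pr,BL}. This gives
\begin{equation}\label{eq:tail}
N(R/4)\le2^{-R/(4s_0)}=\exp\big(-cR^{\alpha/(1+\alpha)}\big)\,.
\end{equation}

On the other hand, $\varphi(x)\le e^\lambda\int p_1(x,z)\varphi(z)\,dz\le C$, and so $\int_{\{s\le s_0\}}\varphi\ge c$. Let $|x-(R/2,0)|<1/8$, so that $B=B(x,1/8)\subset D$. Since $\varphi=\lambda G^\infty_D\varphi$, the strong Markov property and the L\'evy system yield
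$$
\varphi(x)\ge E_x\varphi(X_{\tau_B})\ge c\,E_x\tau_B\,R^{-d-\alpha}\int_{\{s\le s_0\}}\varphi\ \ge\ cR^{-d-\alpha}\,.
$$
Thus $N(R/4)\ge cR^{-2(d+\alpha)}$, which contradicts (\ref{eq:tail}) for large $R$.
\end{proof}

Theorem~\ref{t:gs} shows that some upper bound on $\kappa$ is needed in Theorem~\ref{t:conc}. Indeed, for bounded convex $D$ we have $E_x\tau_D^n=n\,G^\infty_D(E_\cdot\tau_D^{n-1})(x)$. By induction, $(E_x\tau_D^n)^{1/(n\alpha)}$ is concave for all positive integers $n\le1+1/\alpha$. If every $\kappa$ were admissible, this would hold for all $n$. But $\lambda^nE_x\tau_D^n/n!$ converges to a positive multiple of $\varphi(x)$, so $\varphi$ would be log-concave.

Two questions are not answered here. We do not know whether $\lambda^{-1/\alpha}$ is superadditive under Minkowski addition of domains, as it is for the Laplacian \cite{BL}. Nor have we decided whether the superlevel sets of the ground state of a convex domain must be convex. Theorem~\ref{t:surv} suggests that they need not be.

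\begin{thebibliography}{99}

\bibitem{Ba}
K.~Ball.
\newblock Logarithmically concave functions and sections of convex sets in $\mathbb R^n$.
\newblock {\em Studia Math.}, 88:69--84, 1988.

\bibitem{BB}
R.~Ba\~nuelos and K.~Bogdan.
\newblock Symmetric stable processes in cones.
\newblock {\em Potential Anal.}, 21:263--288, 2004.

\bibitem{BD}
R.~Ba\~nuelos and D.~DeBlassie.
\newblock On the first eigenfunction of the symmetric stable process in a bounded Lipschitz domain.
\newblock {\em Potential Anal.}, 42:573--583, 2015.

\bibitem{BKM}
R.~Ba\~nuelos, T.~Kulczycki, and P.~J. M\'endez-Hern\'andez.
\newblock On the shape of the ground state eigenfunction for stable processes.
\newblock {\em Potential Anal.}, 24:205--221, 2006.

\bibitem{LNM}
K.~Bogdan, T.~Byczkowski, T.~Kulczycki, M.~Ryznar, R.~Song, and Z.~Vondra\v{c}ek.
\newblock {\em Potential analysis of stable processes and its extensions}.
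\newblock Lecture Notes in Mathematics 1980. Springer, Berlin, 2009.

\bibitem{BG}
K.~Bogdan and T.~Grzywny.
\newblock Heat kernel of fractional Laplacian in cones.
\newblock {\em Colloq. Math.}, 118:365--377, 2010.

\bibitem{BGR}
K.~Bogdan, T.~Grzywny, and M.~Ryznar.
\newblock Heat kernel estimates for the fractional Laplacian with Dirichlet conditions.
\newblock {\em Ann. Probab.}, 38:1901--1923, 2010.

\bibitem{BPW}
K.~Bogdan, Z.~Palmowski, and L.~Wang.
\newblock Yaglom limit for stable processes in cones.
\newblock {\em Electron. J. Probab.}, 23, no.~11:1--19, 2018.

\bibitem{BSS}
K.~Bogdan, B.~Siudeja, and A.~St\'os.
\newblock Martin kernel for fractional Laplacian in narrow cones.
\newblock {\em Potential Anal.}, 42:839--859, 2015.

\bibitem{Bo75}
C.~Borell.
\newblock Convex set functions in $d$-space.
\newblock {\em Period. Math. Hungar.}, 6:111--136, 1975.

\bibitem{Bo85}
C.~Borell.
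\newblock Greenian potentials and concavity.
\newblock {\em Math. Ann.}, 272:155--160, 1985.

\bibitem{BL}
H.~J. Brascamp and E.~H. Lieb.
\newblock On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
\newblock {\em J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{CKS}
Z.-Q. Chen, P.~Kim, and R.~Song.
\newblock Heat kernel estimates for the Dirichlet fractional Laplacian.
\newblock {\em J. Eur. Math. Soc.}, 12:1307--1329, 2010.

\bibitem{Co}
A.~Colesanti.
\newblock Brunn--Minkowski inequalities for variational functionals and related problems.
\newblock {\em Adv. Math.}, 194:105--140, 2005.

\bibitem{Ge}
R.~K. Getoor.
\newblock First passage times for symmetric stable processes in space.
\newblock {\em Trans. Amer. Math. Soc.}, 101:75--90, 1961.

\bibitem{Ke}
A.~U. Kennington.
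\newblock Power concavity and boundary value problems.
\newblock {\em Indiana Univ. Math. J.}, 34:687--704, 1985.

\bibitem{Ko}
N.~J. Korevaar.
\newblock Convex solutions to nonlinear elliptic and parabolic boundary value problems.
\newblock {\em Indiana Univ. Math. J.}, 32:603--614, 1983.

\bibitem{Ku}
T.~Kulczycki.
\newblock On concavity of solutions of the Dirichlet problem for the equation $(-\Delta)^{1/2}\varphi=1$ in convex planar regions.
\newblock {\em J. Eur. Math. Soc.}, 19:1361--1420, 2017.

\bibitem{ML}
L.~G. Makar-Limanov.
\newblock Solution of Dirichlet's problem for the equation $\Delta u=-1$ in a convex region.
\newblock {\em Math. Notes}, 9:52--53, 1971.

\bibitem{NR}
M.~Novaga and B.~Ruffini.
\newblock Brunn--Minkowski inequality for the $1$-Riesz capacity and level set convexity for the $1/2$-Laplacian.
\newblock {\em J. Convex Anal.}, 22:1125--1134, 2015.

\bibitem{Pr}
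A.~Pr\'ekopa.
\newblock On logarithmic concave measures and functions.
\newblock {\em Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{Sa}
K.~Sato.
\newblock {\em L\'evy processes and infinitely divisible distributions}.
\newblock Cambridge University Press, Cambridge, 1999.

\end{thebibliography}

\end{document}
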